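\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\Pb{\mathbb P}
\newcommand\Eb{\mathbb E}
\newcommand\cL{\mathcal L}
\newcommand\cH{\mathcal H}
\newcommand\cN{\mathcal N}
\DeclareMathOperator{\wt}{wt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\title[Martin boundaries without symmetry]{Martin boundaries of relatively hyperbolic groups without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dussaule and Gekhtman determined, up to the spectral radius, the Martin boundary of a symmetric finitely supported random walk on a group hyperbolic relative to virtually abelian subgroups. We extend their theorem to measures with superexponential moments in an open neighborhood of the symmetric ones. We then show that symmetry cannot simply be dropped: there is a finitely supported admissible measure on a hyperbolic group whose Martin boundary at the spectral radius is not the Gromov boundary. For this measure, the uniform Ancona inequalities expected by Gou\"ezel fail, and so does the local limit theorem with exponent $3/2$.
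\end{abstract}
\maketitle

\section{Introduction}
\subsection{Martin boundaries up to the spectral radius}
Let $\Gamma$ be a finitely generated non-amenable group, with word distance $d$, word length $|\cdot|$ and balls $B_n$ about $e$. A probability measure $\mu$ is \emph{admissible} if its support generates $\Gamma$ as a semigroup. Its Green function and Martin kernel are
$$G_r(x,y)=\sum_{n\ge0}r^n\mu^{*n}(x^{-1}y),\qquad K_r(x,y)=\frac{G_r(x,y)}{G_r(e,y)}.$$
As in \cite{DG}, we call the radius of convergence $R=R(\mu)$ the \emph{spectral radius}. By a theorem of Guivarc'h, $G_R$ is finite \cite[Theorem~7.8]{W}. For $0<r\le R$, a sequence $y_n\to\infty$ converges in the \emph{$r$-Martin compactification} when $K_r(\cdot,y_n)$ converges pointwise. A boundary point is \emph{minimal} if its kernel spans an extremal ray of the cone of positive $r\mu$-harmonic functions.

For finitely supported measures on hyperbolic groups and $r<R$, Ancona \cite{A} identified the Martin boundary with the Gromov boundary. Gou\"ezel \cite{G1}, building on work with Lalley \cite{GL}, reached $r=R$ for symmetric measures, and later allowed superexponential tails \cite{G2}. He removed the symmetry assumption for cocompact Fuchsian groups. In the introduction of \cite{G1}, he states the expectation that the underlying Ancona inequalities hold without symmetry on every hyperbolic group.

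\subsection{Random walks on relatively hyperbolic groups}
Suppose that $\Gamma$ is hyperbolic relative to virtually abelian subgroups. The $1$-Martin boundary of a finitely supported measure was found in \cite{DGGP}, using \cite{GGPY} and \cite{D}. The main theorem of Dussaule and Gekhtman \cite{DG} treats all $r\le R$ for \emph{symmetric finitely supported} measures. The answer is the \emph{$r$-geometric boundary}: the Bowditch boundary in which each parabolic point is blown up to a sphere, unless $r=R$ and the point is spectrally degenerate. Under the same hypotheses, Dussaule, Peign\'e and Tapie \cite[Theorem~4.1]{DPT} completed the proof that the Martin boundary is stable in the sense of Picardello and Woess \cite{PW}.

We weaken both hypotheses on the measure. Let $\mathcal P(\Gamma)$ be the set of admissible probability measures for which all the norms $\sum_g|\mu(g)|\mathrm e^{k|g|}$, $k\ge0$, are finite, with the topology defined by these norms.

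\begin{theorem}\label{main}
Let $\Gamma$ be a non-elementary relatively hyperbolic group with virtually abelian parabolic subgroups. There is an open set $\mathcal U\subset\mathcal P(\Gamma)$, containing every symmetric measure of $\mathcal P(\Gamma)$, with the following property. Let $\mu\in\mathcal P(\Gamma)$ and $0<r\le R$, and assume that $r<R$ or $\mu\in\mathcal U$. Then the identity of $\Gamma$ extends to an equivariant homeomorphism between the $r$-geometric and the $r$-Martin compactifications, and every boundary point is minimal.
\end{theorem}

The family of parabolic subgroups may be empty. To our knowledge, the statement about non-symmetric measures at $r=R$ is new even for general hyperbolic groups. Our second result shows that one cannot take $\mathcal U=\mathcal P(\Gamma)$, and it disproves Gou\"ezel's expectation.

\begin{theorem}\label{counter}
There are a non-elementary hyperbolic group $\Gamma$ and an admissible probability measure $\mu$ supported on nine elements with the following properties.
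\begin{enumerate}
\item Two sequences in $\Gamma$ converge to the same point of the Gromov boundary but have no common accumulation point in the $R$-Martin boundary.
\item There is no $C$ such that $G_R(x,y)\le CG_R(x,z)G_R(z,y)$ whenever $z$ lies on a geodesic from $x$ to $y$.
\item $\sum_n nR^n\mu^{*n}(e)<\infty$.
\end{enumerate}
\end{theorem}

By (1), the identity does not extend continuously from the $r$-Martin compactification, $r<R$, to the $R$-Martin compactification. Thus this Martin boundary is not stable. Instability of a different kind was known for reflected walks on a half-space \cite{I}. By (3), the asymptotics $\mu^{*n}(e)\sim CR^{-n}n^{-3/2}$ of \cite{G1} does not extend to non-symmetric measures.

\subsection{Occupation times and Ancona inequalities}
In place of the barrier construction of \cite{G1,DG}, we study the mean time $T_n$ that a path with prescribed endpoints spends in $B_n$. If $T_n$ grows slowly, Markov's inequality gives Ancona inequalities, even with unbounded jumps. Conversely, Ancona inequalities force $T_n$ to grow polynomially. This gain lets us perturb the measure. Our condition on $T_n$ is analogous to the $3G$ conditions of classical potential theory.

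In Theorem~\ref{counter}, the walk follows at no cost certain exponentially distorted paths. They are produced by composing two substitutions along a non-periodic sequence $\omega$, which is encoded in two of the weights of $\mu$. Paths running parallel to them correspond to sequences other than $\omega$ and are penalized, so the walk does not move towards the geodesic.

\subsection{Organization of the paper}
Section~\ref{S2} collects the geometric background. Section~\ref{S3} bounds occupation times, and Section~\ref{S4} deduces Theorem~\ref{main}. Theorem~\ref{counter} is proved in Section~\ref{S5}.

\section{Relatively hyperbolic groups and their compactifications}\label{S2}
\subsection{The Floyd distance}
Until the end of Section~\ref{S4}, $\Gamma$ is as in Theorem~\ref{main} and $\overline\Gamma$ is its Bowditch compactification. A \emph{parabolic coset} is a left coset of one of finitely many representatives of the conjugacy classes of maximal parabolic subgroups. To a parabolic point $\xi$ we attach its coset $P$, a subgroup $A\cong\Z^d$ of finite index in its stabilizer, and an $A$-equivariant nearest point projection $\pi:\Gamma\to A$. The map $\pi$ is at bounded distance from the projection to $P$.

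Fix $\lambda<1$ close enough to $1$. The Floyd distance $\delta_z$ is the path distance in which edges at distance $n$ from $z$ have length $\lambda^n$. We use the following known facts, for suitable $\epsilon_0\in(0,1)$ and $D$.
\begin{itemize}
\item[(G1)] The identity extends to a continuous equivariant map from the Floyd completion onto $\overline\Gamma$ \cite{Ge}. Hence subsets of $\Gamma$ with disjoint closures in $\overline\Gamma$ are at positive $\delta_e$-distance.
\item[(G2)] If $\delta_z(x,y)\ge\epsilon$, every geodesic $[x,y]$ passes within $C(\epsilon)$ of $z$ \cite[Lemma~1]{K}.
\item[(G3)] The transition points $z$ of a geodesic $[x,y]$, $x\ne y$, among which we count its endpoints, satisfy $\delta_z(x,y)\ge\epsilon_0$ \cite[Corollary~5.10]{GP}. Two consecutive ones lie in the $D$-neighborhood of a parabolic coset, or are adjacent. Parabolic subgroups are undistorted. See \cite{H}.
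\item[(G4)] If $d(\pi x,\pi y)\ge D$, then $\delta_{\pi x}(x,y)\ge\epsilon_0$. Moreover $y_n\to\xi$ if and only if $\pi y_n\to\infty$. See \cite[Section~1]{S} and \cite[Section~4.1]{DG}. Here the constants may depend on $A$.
\end{itemize}

\subsection{Spectral degeneracy and geometric boundaries}
For $N\subset\Gamma$, let $p_N$ be the first return kernel of $r\mu$ to $N$. Its Green function is the restriction of $G_r$ to $N$. Call the parabolic point $\xi$ \emph{$r$-degenerate} if $\sum_kt^kp_P^k(x,x)$ has radius of convergence $1$. For $r=R$ this is the spectral degeneracy of \cite{DG}. For $r<R$ it never happens, since the radius is at least $R/r$.

\begin{definition}[\cite{DG}]\label{geo}
A sequence $y_n\to\infty$ converges in the $r$-geometric compactification if and only if it converges in $\overline\Gamma$ to a point $\xi$ and one of the following holds: $\xi$ is conical; $\xi$ is parabolic and $r$-degenerate; or $\xi$ is parabolic and $\pi y_n/\|\pi y_n\|$ converges in $\mathbb S^{d-1}$.
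\end{definition}

\section{Occupation times and deviation inequalities}\label{S3}
Let $\mu\in\mathcal P(\Gamma)$, $r\le R$, and write $G=G_r$. We have the usual inequalities
\begin{equation}\label{harnack}
G(xs,y),\ G(x,ys)\le C_0^{|s|}G(x,y),\qquad G(x,z)G(z,y)\le G(e,e)G(x,y).
\end{equation}
A constant is \emph{controlled} if it depends only on $\Gamma$ and on upper bounds for $r$, $1/r$, $C_0$, $G(e,e)$ and $\sum_s\mu(s)|s|(C_0/\lambda)^{|s|}$.

The \emph{bridge} $\Pb_{x,y}$ gives each path from $x$ to $y$ its $r\mu$-weight divided by $G(x,y)$. It is a killed Markov chain $(X_t)$, and its mean number of visits to $z$ is $V_{x,y}(z)=G(x,z)G(z,y)/G(x,y)$. Put
$$T_n=\sup_{x,y}\sum_{z\in B_n}V_{x,y}(z),\qquad \Theta(\mu,r)=\sup_{n\ge0}\lambda^{n/2}T_n.$$
Between its first and last visits to $B_n$, a bridge is again a bridge. So the supremum defining $T_n$ can be restricted to $x,y\in B_n$, and $T_n$ is a continuous function of finitely many values of $G$. This section proves the following.

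\begin{proposition}\label{theta}
There is an open set $\mathcal U\subset\mathcal P(\Gamma)$ containing the symmetric measures such that $\Theta(\mu,r)<\infty$ whenever $r<R$, or $r=R$ and $\mu\in\mathcal U$.
\end{proposition}

\subsection{Sums of Green functions}
Set $\varphi(x)=G(e,x)G(x,e)$ and $\chi(r)=\sum_x\varphi(x)$. For $r<R$, differentiating the resolvent gives
\begin{equation}\label{der}
(rG_r(x,y))'=\sum_zG(x,z)G(z,y),\qquad (r^2\chi)'=2r\sum_{x,y}G(e,x)G(x,y)G(y,e).
\end{equation}
The next lemma adapts \cite[Lemma~2.5 and Section~3.1]{G1}; see also \cite[Section~3.1]{DG}.

\begin{lemma}\label{sums}
There is a controlled $C$ such that $\sum_{|x|=k}\varphi(x)\le C$ for all $k$ and, if $r<R$, $\chi^3\le C(r^2\chi)'$.
\end{lemma}
\begin{proof}
Orbits in $\overline\Gamma$ are infinite. By (G1) and compactness of $\overline\Gamma^3$, there are $\epsilon>0$ and a finite set $\Sigma$ such that, for all $u,v,w\in\Gamma$, some $s,s'\in\Sigma$ make $u,sv,s'w$ pairwise $\epsilon$-separated for $\delta_e$. Put $x=u^{-1}sv$ and $y=u^{-1}s'w$. By (G2), $u^{-1}$ is at bounded distance from each side of a geodesic triangle $e,x,y$.

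Let $r<R$ and $a_k=\sum_{|x|=k}\varphi(x)$. For $|u|=|v|=k$ and $w=e$, we have $|x|=2k+O(1)$ and $\varphi(u)\varphi(v)\le C\varphi(x)$, and each $x$ comes from boundedly many pairs $(u,v)$. So $a_k^2\le C\sup_ja_j$. This supremum is finite because $\chi(r)$ is, hence it is at most $C$. The case $r=R$ follows by letting $r$ increase to $R$.

Next, $u^{-1}$ is close to the point of $[e,x]$ at distance $\frac12(|x|+|y|-d(x,y))$ from $e$. So $(u,v,w)\mapsto(x,y)$ is boundedly many to one. By \eqref{harnack}, $\varphi(u)\varphi(v)\varphi(w)\le CG(e,x)G(x,y)G(y,e)$. Sum and use \eqref{der}.
\end{proof}

\subsection{Floyd--Ancona inequalities}
\begin{lemma}\label{dev}
Assume $\Theta=\Theta(\mu,r)<\infty$. For a controlled $C$ and all $x,y,\eta$,
\begin{equation}\label{floyd}
\Eb_{x,y}\sum_{t:\,|X_t|>\eta}\delta_e(X_t,X_{t+1})\le C\Theta\lambda^{\eta/2}.
\end{equation}
If $\delta_z(x,y)\ge\epsilon$, the bridge avoids $zB_\eta$ with probability at most $C\Theta\lambda^{\eta/2}/\epsilon$, and
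\begin{equation}\label{ancona}
G(x,y)\le C'G(x,z)G(z,y),
\end{equation}
where $C'$ depends only on $\epsilon$, a bound for $\Theta$ and controlled constants.
\end{lemma}
\begin{proof}
The mean number of steps from $z$ to $zs$ is at most $r\mu(s)C_0^{|s|}V_{x,y}(z)$, and $\delta_e(z,zs)\le|s|\lambda^{|z|-|s|}$. So the left side of \eqref{floyd} is at most $C\sum_{n>\eta}\lambda^nT_n$. The second assertion is Markov's inequality, after translating $z$ to $e$. If $\eta$ makes that probability at most $1/2$, then $\sum_{z'\in zB_\eta}V_{x,y}(z')\ge1/2$, and \eqref{harnack} gives \eqref{ancona}.
\end{proof}

\begin{lemma}\label{poly}
Assume that \eqref{ancona} holds whenever $\delta_z(x,y)\ge\epsilon_0/2$. Then $T_n\le CC'^2(1+n)^{d_0+2}$, where $C$ is controlled and $d_0$ bounds the ranks of the parabolic subgroups.
\end{lemma}
\begin{proof}
Fix $x,y\in B_n$ and a geodesic $[x,y]$. For $z\in B_n\setminus\{x,y\}$, let $z'$ be the last transition point of a geodesic from $z$ to $x$ such that $\delta_{z'}(z,y)\ge\epsilon_0/2$. It exists because $z$ qualifies. If $z'\ne x$, the next transition point $z''$ satisfies $\delta_{z''}(x,y)\ge\epsilon_0/2$, so it is close to $[x,y]$. By (G3), $z'$ therefore lies in a set of at most $C(1+n)^{d_0+1}$ points that does not depend on $z$. Applying \eqref{ancona} twice at $z'$ gives
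$$V_{x,y}(z)\le C'^2V_{x,y}(z')\varphi(z'^{-1}z)\le C'^2G(e,e)\varphi(z'^{-1}z).$$
Since $d(z,z')\le2n$, Lemma~\ref{sums} concludes.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{theta}]
\emph{Step 1: $r<R$.} Let $r<r'<R$ and $x,y\in B_n$. If $\tau$ is the duration of the bridge, then $\Eb_{x,y}(r'/r)^\tau=G_{r'}(x,y)/G_r(x,y)$. Jensen's inequality gives
\begin{equation}\label{sub}
T_n\le1+\frac{\log(C_0^{4n}G_{r'}(e,e))}{\log(r'/r)}.
\end{equation}
Thus $\Theta(\mu,\cdot)$ is finite and continuous on $(0,R)$.

\emph{Step 2: $\mu$ symmetric.} The group $\Gamma$ has the rapid decay property \cite{DS}: convolution by a function $f$ supported in $B_n$ has norm at most $C(1+n)^C\|f\|_2$ on $\ell^2(\Gamma)$. Here $\varphi=G(e,\cdot)^2$. By Lemma~\ref{sums}, the norm $\Lambda_n$ of the matrix $(G(x,y))_{x,y\in B_n}$ grows at most polynomially. This matrix is $(1-p)^{-1}$, where $p=p_{B_n}$ is symmetric with non-negative entries, so $\|p\|=1-1/\Lambda_n$. Let $t=1+1/(2\Lambda_n)$ and let $V$ be the number of visits to $B_n$. For $x,y\in B_n$,
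$$\Eb_{x,y}t^{V-1}=\frac{1}{G(x,y)}\sum_kt^kp^k(x,y)\le2\Lambda_nC_0^{2n}.$$
By Jensen's inequality $T_n$ grows polynomially, uniformly for $r\in[R/2,R]$.

\emph{Step 3: perturbation.} Let $\mu_0$ be symmetric, with spectral radius $R_0$. Let $g_0$ be its Green function at $(e,e)$ and $r=R_0$, and let $\Theta_0=\sup_{[R_0/2,R_0]}\Theta(\mu_0,\cdot)$. For $\mu$ in a neighborhood of $\mu_0$ and $r\in[R_0/2,2R_0]$, controlled constants are uniform as long as $G_r(e,e)\le3g_0$. Under this condition, Lemmas~\ref{dev} and~\ref{poly} give a uniform $n_0$ such that
\begin{equation}\label{boot}
\Theta(\mu,r)\le9\Theta_0\quad\Longrightarrow\quad\lambda^{n/2}T_n\le\Theta_0\ \text{ for all }n>n_0.
\end{equation}

Let $\beta>0$ be small and $r_1=R_0-\beta$. Convolution by $\mu_0$ has norm $1/R_0$ on $\ell^2(\Gamma)$, so for each $r<R_0$ the function $G_r$ depends continuously on $\mu$ at $\mu_0$. Also $R(\mu)=\inf_n\mu^{*n}(e)^{-1/n}$ is upper semicontinuous. Using \eqref{sub}, we can shrink the neighborhood so that
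$$r_1<R(\mu)\le R_0+\beta,\qquad G_{r_1}(e,e)\le\tfrac54g_0,\qquad\Theta(\mu,r_1)\le2\Theta_0.$$
Let $r_*$ be the largest $r\le R(\mu)$ with $G_r(e,e)\le3g_0$. Integrating the differential inequality of Lemma~\ref{sums} gives $\chi(r)\le C(r_*-r)^{-1/2}$ on $[r_1,r_*)$. Then \eqref{der} and \eqref{harnack} give
$$G_{r_*}(x,y)\le G_{r_1}(x,y)+CC_0^{d(x,y)}\sqrt\beta.$$
Since $G_{r_1}(x,y)\ge C_0^{-d(x,y)}$, we may choose $\beta$ at the outset so that $G_{r_*}\le2G_{r_1}$ on $B_{n_0}\times B_{n_0}$. This forces $r_*=R(\mu)$. It also gives $\lambda^{n/2}T_n\le8\Theta_0$ for $n\le n_0$ and $r\in[r_1,R(\mu)]$. By \eqref{boot}, the continuous function $\Theta(\mu,\cdot)$ takes no value in $(8\Theta_0,9\Theta_0]$ on $[r_1,R(\mu))$, so it stays at most $8\Theta_0$. The bound extends to $R(\mu)$ by continuity of each $T_n$. Let $\mathcal U$ be the union of these neighborhoods.
\end{proof}

\section{Identification of the Martin boundary}\label{S4}
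Theorem~\ref{main} follows from Proposition~\ref{theta} and the next statement.

\begin{proposition}\label{martin}
If $\mu\in\mathcal P(\Gamma)$ and $\Theta(\mu,r)<\infty$, then the $r$-Martin and $r$-geometric compactifications coincide, and every boundary point is minimal.
\end{proposition}

The plan is that of \cite{GGPY,DGGP,DG}. We give the proofs, since symmetry and finite support are not available. Write $K=K_r$. By \eqref{harnack} and dominated convergence, each Martin boundary point is an $r\mu$-harmonic function $h$ with $h(e)=1$.

\subsection{Fibers and conical limit points}
\begin{lemma}\label{fiber}
The identity extends to a continuous map $\Pi$ from the Martin compactification onto $\overline\Gamma$. The measure representing a boundary point $h$ on the minimal boundary is carried by $\Pi^{-1}(\Pi h)$. The fiber of a conical point is a single minimal point.
\end{lemma}
\begin{proof}
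Let $K(\cdot,y_n)\to h$, and pass to a subsequence so that $y_n\to\zeta$ in the Floyd completion. Let $\Pb^h$ be the law of the chain started at $e$ with transitions $r\mu(x^{-1}x')h(x')/h(x)$. The probability of each initial segment under $\Pb_{e,y_n}$ converges to its probability under $\Pb^h$. Bound $\delta_e(X_t,y_n)$ by the Floyd length of the steps after time $t$. Then Fatou's lemma and \eqref{floyd} give
$$\Eb^h\delta_e(X_t,\zeta)\le C\lambda^{\eta/2}+C_\eta\sum_{k\ge t}r^k\mu^{*k}(B_\eta).$$
So $X_t\to\zeta$ in probability. Hence $h$ determines $\zeta$, and (G1) defines $\Pi$. If $h=\int h'\,dm(h')$, then $\Pb^h=\int\Pb^{h'}dm(h')$, so $\Pi h'=\Pi h$ almost surely.

If $\xi$ is conical, there are $z_k\in\Gamma$ and $\alpha\ne\beta$ with $z_k^{-1}\xi\to\alpha$ and $z_k^{-1}x\to\beta$ for every $x\in\Gamma$. By (G1) there is $\epsilon>0$ such that, if $y_n\to\xi$, then $\delta_{z_k}(x,y_n)\ge\epsilon$ for $k\ge k(x)$ and all $n$ large in terms of $k$. By \eqref{ancona} and \eqref{harnack}, every $h\in\Pi^{-1}(\xi)$ satisfies $C^{-1}\le h(x)/K(x,z_k)\le C$ for large $k$. Any two functions in the fiber are thus comparable. One of them is minimal, so they are all equal.
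\end{proof}

\subsection{Parabolic limit points}
Fix a parabolic point $\xi$, with $P,A,\pi$ as in Section~\ref{S2}. Let $N_\eta$ be the $\eta$-neighborhood of $A$ and $p_\eta=p_{N_\eta}$.

\begin{lemma}\label{moments}
For every $M>0$ and all large $\eta$, we have $p_\eta(x,y)\le C_\eta\mathrm e^{-Md(x,y)}$.
\end{lemma}
\begin{proof}
Put $\rho(x,y)=d(\pi x,\pi y)$. By (G4) and (G2), if $\rho(x,y)\ge D$, then both $d(x,\pi x)$ and $\rho(x,y)$ are at most $d(x,y)+C$.

For a bridge from $x$ to $y$, let $\tau$ be the first time at which $\rho(x,X_\tau)\ge D$. Let $\mathcal B$ be the event that $\tau$ exists and $X_t\notin N_\eta$ for $t<\tau$. We claim that, for large $\eta$ and all $x,y$,
$$\Eb_{x,y}\big[\mathrm e^{M\rho(x,X_\tau)};\mathcal B\big]\le\tfrac12.$$
We may assume $\pi x=e$. By (G4) and \eqref{floyd}, $\Pb_{x,y}(\mathcal B)\le C\lambda^{\eta/2}$. This handles the part of $\mathcal B$ where $\rho(x,X_\tau)<2D$. On the other part, the last step $z\to zs$ has $\rho(z,zs)\ge D$. Then $\eta<|z|\le|s|+C$ and $\rho(x,X_\tau)\le|s|+C$. This part contributes at most
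$$\sum_{|s|\ge\eta-C}r\mu(s)C_0^{|s|}\mathrm e^{M(|s|+C)}T_{|s|+C},$$
which tends to $0$ as $\eta\to\infty$. The claim follows.

Now iterate the stopping time. The strong Markov property shows that the bridge avoids $N_\eta$ before its last point with probability at most $\mathrm e^{MD-M\rho(x,y)}\sum_k2^{-k}$. For $x,y\in N_\eta$, decomposing according to the first step gives
$$p_\eta(x,y)\le2\mathrm e^{MD}\sum_sr\mu(s)\mathrm e^{-M\rho(xs,y)}G(xs,y)\le C_\eta(C_0\mathrm e^{-M})^{d(x,y)}.$$
Finally, replace $M$ by $M+\log C_0$.
\end{proof}

Let $N=Ax_1\sqcup\dots\sqcup Ax_k$. For $u\in\R^d$, let $\varrho_N(u)$ be the Perron eigenvalue of the matrix $F_{ij}(u)=\sum_{a\in A}p_N(x_i,ax_j)\mathrm e^{u\cdot a}$, with $\varrho_N(u)=\infty$ if an entry is infinite. The Green series of $p_N$ has radius of convergence $1/\min\varrho_N$; see \cite[\S8.B]{W}, and exhaust $p_N$ by irreducible kernels of finite range. In particular $\min\varrho_N\le1$. By \eqref{harnack}, $\varrho_N(u)<1$ if and only if $\sum_aG(e,a)\mathrm e^{u\cdot a}<\infty$, a condition independent of $N$. Comparing with $N=P$, we see that $\xi$ is $r$-degenerate exactly when $\min\varrho_N=1$.

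If $e\in N$ and $\varrho_N(u)=1$, the Perron eigenvector gives a unique positive $p_N$-harmonic function $f_u$ with $f_u(ax)=\mathrm e^{u\cdot a}f_u(x)$ and $f_u(e)=1$. We use Dussaule's extension of the Ney--Spitzer theorem \cite[Section~3]{D}, applied to the strongly irreducible kernel $(1+p_N)/2$, which has the same Martin kernel as $p_N$. It reads as follows.
\begin{quote}
The function $\varrho_N$ is strictly convex on the interior of the set where it is finite. Suppose that $\{\varrho_N\le1\}$ is a compact subset of this interior and that $\min\varrho_N<1$. Then $u\mapsto\nabla\varrho_N(u)/\|\nabla\varrho_N(u)\|$ is a homeomorphism from $\{\varrho_N=1\}$ onto $\mathbb S^{d-1}$. If $a_n\to\infty$ in the direction corresponding to $u$, then $K(x,a_ny)\to f_u(x)$ for all $x,y\in N$.
\end{quote}

\begin{lemma}\label{parab}
Let $y_n\to\xi$ and $a_n=\pi y_n$. If $\xi$ is $r$-degenerate, then $K(\cdot,y_n)$ has a limit independent of the sequence. Otherwise, if $a_n/\|a_n\|\to\vartheta$, then $K(\cdot,y_n)$ has a limit $h_\vartheta$ depending only on $\vartheta$. On $A$ we have $h_\vartheta(a)=\mathrm e^{u(\vartheta)\cdot a}$, and $\vartheta\mapsto u(\vartheta)$ is injective.
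\end{lemma}
\begin{proof}
Take $N=N_\eta$. If $\varrho_N(u)\le1$, the Perron eigenvector gives a positive superharmonic function equal to $\mathrm e^{u\cdot a}$ on $A$. Hence $G(e,a)\mathrm e^{u\cdot a}\le G(e,e)$ for all $a$, which bounds $u$ independently of $\eta$. By Lemma~\ref{moments}, the compactness hypothesis above holds for large $\eta$.

We first prove the statement for the sequences $a_ny$, with $y$ fixed and a limit independent of $y$. In the non-degenerate case this is the quoted theorem, since $\eta$ is arbitrary. In the degenerate case $\{\varrho_N=1\}$ is a single point $u$. Let $f$ be minimal $p_\eta$-harmonic. Since $A$ is abelian and has finitely many orbits in $N$, irreducibility gives $f(a\,\cdot)\le C_af$. So $f(a\,\cdot)$ is proportional to $f$ for every $a$, and $f$ is proportional to $f_u$. Thus $f_u$ is the only normalized positive harmonic function. Every accumulation point of $K(\cdot,a_ny)|_N$ is harmonic, by Lemma~\ref{moments} and dominated convergence, so it equals $f_u$.

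Call $h$ the limit just obtained, and fix $x$ and $\eta$. For large $n$, by (G4) and Lemma~\ref{dev}, the bridge from $x$ to $y_n$ meets $a_nB_\eta$ with probability $1-O(\lambda^{\eta/2})$. Cutting at the last visit gives
$$(1-O(\lambda^{\eta/2}))\,G(x,y_n)=\sum_{y\in B_\eta}G(x,a_ny)c_n(y),$$
with $c_n(y)\ge0$ independent of $x$. Divide by the same identity for $x=e$, let $n\to\infty$, and then let $\eta\to\infty$. We get $K(x,y_n)\to h(x)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{martin}]
By Lemmas~\ref{fiber} and~\ref{parab}, the sequences converging in the Martin boundary are exactly those of Definition~\ref{geo}. So the compactifications coincide, and the identification is equivariant by density of $\Gamma$. A fiber reduced to one point is minimal by Lemma~\ref{fiber}. The measure $m$ representing $h_\vartheta$ is carried by its fiber, so $\int\mathrm e^{(u(\vartheta')-u(\vartheta))\cdot a}dm(\vartheta')=1$ for all $a\in A$. Using $a$ and $2a$, we see that the integrand has variance $0$. Hence $m$ is the Dirac mass at $\vartheta$, and $h_\vartheta$ is minimal.
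\end{proof}

\section{Instability without symmetry}\label{S5}
We now prove Theorem~\ref{counter}. The notation of this section is independent of Sections~\ref{S2}--\ref{S4}.

\subsection{The group}
Let $F$ be the free group on $a,b$, let $\ell$ be its word length, and let $F^+$ be the monoid of positive words, including $e$. We choose four positive words $\phi_i(c)$, with $i\in\{0,1\}$ and $c\in\{a,b\}$, of the same large length $L$, and call them \emph{blocks}. For $\theta\in\R^{\{a,b\}}$, let $(A_i\theta)(c)$ be the sum of $\theta$ over the letters of $\phi_i(c)$, plus the number of factors $ab$ in $\phi_i(c)$. We use the supremum norm on $\R^{\{a,b\}}$.

\begin{lemma}
For large $L$, the blocks can be chosen so that:
\begin{itemize}
\item[(B1)] $\phi_i(c)$ begins and ends with $c$;
\item[(B2)] no word of length at least $L/20$ occurs twice in the blocks;
\item[(B3)] the affine map $A_i$ has a $\frac12$-Lipschitz inverse, and if $|A_i\theta|\le1$, then $|\theta|\le\frac12$ and both coordinates of $A_{1-i}\theta$ are at most $-4$.
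\end{itemize}
\end{lemma}
\begin{proof}
Impose (B1) and choose the other letters of $\phi_i(c)$ independently, equal to $a$ with probability $p_{ic}$, where $(p_{0a},p_{0b},p_{1a},p_{1b})=(\frac15,\frac25,\frac35,\frac45)$. A union bound gives (B2) with probability tending to $1$. The map $A_i/L$ converges in probability to the invertible map $\theta\mapsto(Q_\theta(p_{ic}))_c$, where
$$Q_\theta(p)=p\theta(a)+(1-p)\theta(b)+p(1-p).$$
The zero of this map is the $\theta$ with $Q_\theta(p)=-(p-p_{ia})(p-p_{ib})$. It has norm $12/25$ and satisfies $Q_\theta(p_{1-i,c})\le-2/25$. This gives (B3).
\end{proof}

By (B1), the endomorphisms $\phi_i$ of $F$ send reduced words to reduced words. Let
$$\Gamma=\langle a,b,t_0,t_1\mid t_ict_i^{-1}=\phi_i(c),\ i\in\{0,1\},\ c\in\{a,b\}\rangle.$$
This is a multiple HNN extension of $F$. By (B2) the presentation is $C'(1/6)$, so $\Gamma$ is non-elementary hyperbolic. The \emph{height} is the homomorphism $\Gamma\to\Z$ sending $t_0,t_1$ to $1$ and $F$ to $0$.

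For $\alpha\in\{0,1\}^k$, put $t_\alpha=t_{\alpha_1}\cdots t_{\alpha_k}$ and $\Phi_\alpha(u)=t_\alpha ut_\alpha^{-1}$. The positive word $\Phi_\alpha(c)$ is a \emph{tile} of \emph{type} $\alpha$ and \emph{level} $k$. Fix the sequence
$$\omega=1\,0\,1\,0^2\,1\,0^3\,1\,0^4\cdots$$
and write $\Phi_n=\Phi_{\omega_1\cdots\omega_n}$. A type or a tile is \emph{good} if $\alpha$ is a prefix of $\omega$, and \emph{bad} otherwise. The \emph{depth} of $\alpha$ is the number of its letters after its longest good prefix. Let $\cL$ be the set of factors of good tiles, and $\cL^k$ the set of products of $k$ words of $\cL$. These sets are closed under taking factors. For $v\in F^+$, let $E(v)$ be the largest number of disjoint bad tiles occurring in $v$. Clearly $E(vv')\le E(v)+E(v')+1$.

A \emph{skyline} is a word in $a,b,t_0^{\pm1},t_1^{\pm1}$ whose stable letters form a balanced system of non-empty brackets $t_i\cdots t_i^{-1}$. It represents an element of $F^+$. Let $\|v\|$ be the least length of a skyline representing $v$. Then $v$ is a product of at most $\|v\|$ tiles, and $\ell(v)\le L^{\|v\|}$.

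From now on, constants $C$ depend only on the blocks. We record four facts.
\begin{itemize}
\item[(T1)] \emph{An occurrence of a tile of type $j\beta$ in $\phi_i(u)$, $u\in F$, has $j=i$ and is the image of an occurrence of type $\beta$ in $u$.} Indeed, by (B2) each of its blocks is a block of $\phi_i(u)$. Hence $E=0$ on $\cL$, and a tile of depth $d\ge1$ has $L^{d-1}\le E\le L^d$.
\item[(T2)] \emph{Distinct occurrences of tiles of level $k\ge1$ in a reduced word share fewer than $L^k/3$ letters.} This follows from (B2) and (T1) by induction. So a point lies in at most two of them, and $v\in F^+$ contains at most $2E(v)$ bad tiles of each level.
\item[(T3)] \emph{A common suffix of good types of lengths $k<k'$ has length at most $4\sqrt k$.} Indeed, each word $10^j1$ occurs at most once in $\omega$, so the suffix contains at most one $1$.
\item[(T4)] \emph{Each $z\in\cL$ is a product of at most $C\log(2+\ell(z))$ good tiles, and $\|z\|\le C\log(2+\ell(z))$.} To see this, write $z=s\phi_{\omega_1}(z')s'$ with $\ell(s),\ell(s')<L$ and iterate.
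\end{itemize}

\subsection{Runs and their weights}
For $|\theta|\le1$ and $\kappa\ge0$, define a finite measure $\nu$ on $\Gamma$ by
$$\nu(a)=2^{\theta(a)},\quad\nu(b)=2^{\theta(b)},\quad\nu(ab)=\nu(a)\nu(b),\quad\nu(a^{-1})=\nu(b^{-1})=\nu(t_i^{\pm1})=\kappa.$$
The last six steps are the \emph{defects}. A \emph{path} $\gamma$ is a finite sequence of these nine steps. It has a value $\bar\gamma\in\Gamma$, a duration $|\gamma|$ and a weight $\wt(\gamma)$. It is \emph{positive} if $\bar\gamma\in F^+$. A non-empty positive path is \emph{prime} if it is not a concatenation of two non-empty positive paths. Every positive path is a concatenation of primes, possibly in several ways. Primes other than the single steps $a,b,ab$ are \emph{excursions}. They contain a defect and have duration at least $2$.

Put $M=200$. Fix an integer $N$, which will eventually tend to infinity, and let $\mathcal E$ be the finite set of excursions with duration at most $N$ and value in $\cL^{3M}$. Those with value outside $\cL^M$ are \emph{jumps}. A \emph{run} is a possibly empty concatenation of steps $a,b,ab$ and of elements of $\mathcal E$ that are not jumps. Let $Z(v)$ be the total weight of the set of runs with value $v$. For an exponent $q\ge1$ chosen below, set
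$$\cH=\sum_{\eta\in\mathcal E}\wt(\eta)\,|\eta|\,(2+\ell(\bar\eta))^q\Big(1+\frac1{Z(\bar\eta)}\Big).$$
Let $\iota(v,v')$ be $1$ if $v$ ends with $a$ and $v'$ begins with $b$, and $0$ otherwise.

\begin{lemma}\label{mult}
If $\cH\le\epsilon\le1/100$, then $Z(e)\le2$ and, with absolute implied constants,
$$Z(c)=(1+O(\epsilon))\nu(c),\qquad Z(vv')=(1+O(\epsilon))\,2^{\iota(v,v')}Z(v)Z(v')$$
for $c\in\{a,b\}$ and $v,v'\in F^+$. Moreover, summing over the runs with value $v$,
\begin{equation}\label{duration}
\sum\wt(\gamma)(1+|\gamma|)\le2(1+\ell(v))Z(v).
\end{equation}
\end{lemma}
\begin{proof}
We have $1\le Z(e)\le(1-\epsilon)^{-1}$ and $\nu(c)\le Z(c)\le Z(e)^2(\nu(c)+\epsilon)$, and every $Z(v)$ is finite. Let $Z^*(v)$ be the weight of the runs with value $v$ that visit $v$ only at their end. Concatenation gives $Z(vv')\ge Z^*(v)Z(v')$.

We prove $Z(v)Z(v')\le2Z(vv')$ by induction on $\ell(vv')$. We may assume $v,v'\ne e$. By induction,
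\begin{equation}\label{three}
Z(x)Z(y)\le4Z(v)/Z(z)\quad\text{whenever }v=xzy\text{ in }F^+.
\end{equation}
A run that visits $v$ before its end does so during an excursion $\eta$, with $v=x\bar\eta y$. For each $\eta$ there are at most $|\eta|$ possibilities for $x$. So \eqref{three} gives $Z^*(v)\ge(1-4\epsilon)Z(v)$, which completes the induction. These two bounds now hold for all $v$.

Fix a factorization of each run with value $vv'$. By \eqref{three}, the runs in which an excursion straddles the point $v$ weigh at most $4\epsilon Z(vv')$. The other runs are cut at $v$, or straddle it with a step $ab$. This proves the case $\iota=0$. If $v=ua$ and $v'=bu'$, we get
$$2\nu(ab)Z^*(u)Z(u')\le Z(vv')\le\frac{Z(v)Z(v')+\nu(ab)Z(u)Z(u')}{1-4\epsilon},$$
where the lower bound counts the two ways of spelling $ab$. The case $\iota=0$, applied to $u\cdot a$ and $b\cdot u'$, finishes the estimate. Finally, $|\gamma|$ is at most $\ell(v)$ plus the durations of the excursions of $\gamma$, so \eqref{three} gives \eqref{duration}.
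\end{proof}

Fix $\epsilon$ so that the factors $1+O(\epsilon)$ lie between $2^{-1/(2L)}$ and $2^{1/(2L)}$. Put $\theta_n(c)=\log_2Z(\Phi_n(c))$. The tile $\Phi_n(c)$ begins and ends with $c$. So, if $\cH\le\epsilon$,
\begin{equation}\label{rg}
|\theta_0-\theta|\le\tfrac12,\qquad\big|\log_2Z(\Phi_n(\phi_i(c)))-(A_i\theta_n)(c)\big|\le\tfrac12.
\end{equation}
Say that $(\theta,\kappa)$ is \emph{tuned} if $\cH\le\epsilon$ and $|\theta_n|\le\frac12$ for all $n$.

\begin{lemma}\label{tuned}
If $(\theta,\kappa)$ is tuned, then $Z(v)\le2^{1+3\|v\|-E(v)/L}$ for $v\in F^+$, and $Z(z)\ge(2+\ell(z))^{-C}$ for $z\in\cL^{3M}$.
\end{lemma}
\begin{proof}
By \eqref{rg}, $|A_{\omega_{n+1}}\theta_n|\le1$. So (B3) and \eqref{rg} give $\log_2Z\le-7/2$ on tiles of depth $1$. Each junction adds at most $3/2$ to $\log_2Z$. A tile of depth $d\ge1$ is a product of $L^{d-1}$ tiles of depth $1$, so it has $\log_2Z\le-L^{d-1}\le-E/L$. Good tiles have $|\log_2Z|\le\frac12$. Writing $v$ as a product of at most $\|v\|$ tiles gives the upper bound, and (T4) gives the lower bound.
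\end{proof}

The main estimate is the following self-improvement.

\begin{proposition}\label{improve}
There are $q$ and $\kappa_0>0$, independent of $N$, such that $\cH\le\epsilon/4$ whenever $(\theta,\kappa)$ is tuned and $\kappa\le\kappa_0$.
\end{proposition}

\subsection{Skeletons of excursions}
Let $\eta\in\mathcal E$ start at $e$ and have value $z$, and let $I$ be the segment $[e,z]$ of the tree $F$. The \emph{trace} of a positive subpath is the segment joining its endpoints in their coset of $F$. A \emph{skeleton} is a decomposition
$$\eta=\sigma_0\gamma_1\sigma_1\cdots\gamma_n\sigma_n$$
with the following properties: $\sigma_0$ and $\sigma_n$ are single steps, every other $\sigma_j$ is a defect or a jump, the $\gamma_j$ are runs, and the traces of these runs and jumps have no edge in $I$. Since $\eta$ is prime, it visits no vertex of $I$ at intermediate times. So cutting at all the defects gives a skeleton.

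Choose a skeleton with the least number $m$ of defects among the $\sigma_j$. Then $m\ge1$, again because $\eta$ is prime. Put $v_j=\bar\gamma_j$ and
$$X=\sum_j\|v_j\|,\quad E=\sum_jE(v_j),\quad Y=\sum_{\sigma_j\text{ jump}}\log(2+\ell(\bar\sigma_j)),\quad Y_0=\log(2+\ell(z)).$$
There are at most $Y$ jumps, so $n\le2m+Y$.

\begin{lemma}\label{red}
Let $j<k$, and let $y$ and $x$ be vertices of the traces of $\gamma_j$ and $\gamma_k$ respectively. If $y^{-1}x\in\cL^M$, then the segment $[y,x]$ has an edge in $I$.
\end{lemma}
\begin{proof}
Factor the two runs as in the definition. Let $y'$ be the last cut point of $\gamma_j$ at or before $y$, and $x'$ the first cut point of $\gamma_k$ at or after $x$. The subpath from $y'$ to $x'$ has value in $\cL^{3M}$. If $[y,x]$ has no edge in $I$, neither has the trace of this subpath. Factoring it into primes then gives a skeleton with no defect among the $\sigma$'s in this part. By minimality, $\sigma_j,\dots,\sigma_{k-1}$ are all jumps. So $\bar\sigma_j\notin\cL^M$ is a factor of $y^{-1}x$, a contradiction.
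\end{proof}

\begin{lemma}\label{entropy}
For every integer $D\ge1$, we have $X\le CD(m+Y+Y_0)+CL^{-D}E$.
\end{lemma}
\begin{proof}
Replace each jump by a shortest skyline for its value, and close the path with the inverse of a shortest skyline for $z$. We obtain a closed edge path $v_1u_1\cdots v_nu_n$, in which $v_j$ is the trace of $\gamma_j$. By (T4), the total length $U$ of the words $u_j$ satisfies $n\le U\le C(m+Y+Y_0)$.

Take a van Kampen diagram $\Delta$ of minimal area for this word; see \cite[Chapter~V]{LS}. Each cell has a \emph{top} $c$, a \emph{bottom} $\phi_i(c)$ and two $t_i$-edges. Cells glued along $t$-edges form corridors, and a $t$-edge lying on no cell counts as a corridor. By minimality, the top $w$ and the bottom $\phi_i(w)$ of a corridor are reduced words. There is no closed corridor, since the inner side of an innermost one would be a reduced loop in a tree.

\emph{Step 1: peeling.} Regard each $v_j$ as a skyline. Whenever $L$ consecutive letters of a skyline run along the bottom of a cell, delete that cell, which replaces $\phi_i(c)$ by $t_ict_i^{-1}$. Also delete any dangling edge read as $t_i^{-1}t_i$ within a skyline. We end with a diagram $\Delta'$ bounded by $\hat v_1u_1\cdots\hat v_nu_n$, where $\hat v_j$ is a skyline for $v_j$. Each bracket of $\hat v_j$ corresponds to a \emph{row} of deleted cells, and each corridor of $\Delta$ alternates between corridors of $\Delta'$ and rows.

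The \emph{type} $\alpha$ of a bracket lists the indices of the brackets containing it, from the outermost one to itself. If its content has value $v$, the corresponding factor $\Phi_\alpha(v)$ of $v_j$ is its \emph{shadow}.

No corridor of $\Delta'$ has both ends on the same skyline. Otherwise an innermost such corridor has its ends separated by a positive word $v$, along which one of its sides runs. If the ends read $t_i^{-1}vt_i$, a further deletion is possible. If they read $t_ivt_i^{-1}$, the corridor and the row of this bracket form a closed corridor of $\Delta$.

\emph{Step 2: area.} Let $\Delta'$ have $\cN$ corridors and $\mathcal A$ cells. The edges labeled $a$ or $b$ form a planar forest. Its contours are made of $S\le4(\cN+U)$ reduced paths, called \emph{sides}: tops and bottoms of corridors, maximal positive subwords of skylines, and single letters of the $u_j$. A leaf can only occur where two sides meet, so there are at most $S$ leaves. The degrees of the branch points therefore sum to at most $3S$. Hence at most $5S$ cells have a branch point or an end of a side in the interior of their bottom.

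The bottom of any other cell faces a single side. That side is not a single letter. It is not part of a skyline, by Step 1. It is not the bottom of a corridor, since (T1) would then give two mirror cells. So it is the top of a corridor, which happens for at most $\mathcal A/L$ cells. Thus $\mathcal A\le10S\le40(\cN+U)$. Each letter $a$ or $b$ of a skyline faces a cell or a letter of some $u_j$, so
\begin{equation}\label{XN}
X\le2\cN+(L+1)\mathcal A+U\le C(\cN+U).
\end{equation}

\emph{Step 3: ladders.} At most $U$ corridors of $\Delta'$ have an end on some $u_j$. Every other one joins $\hat v_j$ to $\hat v_k$ with $j<k$. Call it \emph{forward} if its end on $\hat v_j$ closes a bracket, and \emph{backward} otherwise.

Follow a corridor of $\Delta$, crossing each row from its opening letter to its closing letter. The brackets met have the same height, so they are disjoint intervals of $\partial\Delta'$. They are all run through in the positive direction and are joined by non-crossing chords, so they are met in cyclic order. Hence at most one of these chords is backward. There are thus at most $U$ backward corridors.

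The pairs $\{j,k\}$ joined by a corridor form an outerplanar graph, which can be oriented with out-degrees at most $2$. For one such pair, the corridors end at consecutive stable letters of both skylines, by Step 1. Among these letters on $\hat v_j$, an opening letter is never followed by a closing one, as two corridors and two rows would then close up. So the forward corridors of the pair are consecutive. We call them a \emph{ladder}.

A forward corridor has two types $\alpha,\beta$, those of the brackets at its ends, and a top $w$, read from $\hat v_j$ to $\hat v_k$. Moving one step down its ladder removes the common last letter $i$ of $\alpha$ and $\beta$. It replaces $w$ by $w'$, where
\begin{equation}\label{ladder}
w'=s^{-1}\phi_i(w)s'^{-1}\quad\text{for some }s,s'\in F^+.
\end{equation}

\emph{Step 4: counting.} Call a corridor \emph{regular} if it is forward, $\alpha=\beta$ is good, and $w$ is positive with $\ell(w)\le M$. A forward corridor that is not regular is of one of four kinds.
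\begin{enumerate}
\item It has $\ell(w)>M$. There are at most $\mathcal A/M\le(\cN+U)/5$ of these.
\item It has $\ell(w)\le M$ and $w$ is not positive. By \eqref{ladder}, a non-zero number of negative letters increases strictly down the ladder. So there are at most $M$ of these per ladder, and $2nM$ in all.
\item One of its types is bad. At most $2D$ corridors per ladder have a type of depth between $1$ and $D$. Brackets of a given depth $d\ge1$ in $\hat v_j$ have disjoint shadows, so by (T1) there are at most $L^{1-d}E(v_j)$ of them. The total is at most $4nD+4L^{-D}E$.
\item Its types are good and distinct. Let $b_j$ be the number of brackets of $\hat v_j$. If a ladder has $p$ such corridors, the types of the highest one have a common suffix of length $p$. By (T3), $p\le4\sqrt{\min(b_j,b_k)}$. Using the orientation, the total is at most $8\sum_j\sqrt{b_j}\le8\sqrt{n\cN}$.
\end{enumerate}

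Consider a regular corridor. The end $y$ of the first shadow and the beginning $x$ of the second satisfy $y^{-1}x=\Phi_\alpha(w)\in\cL^M$. By Lemma~\ref{red}, $[y,x]$ has an edge in $I$. Let $[x,y']$ be the second shadow. If the corridor at the closing letter of the second bracket were also regular, we would get a positive segment $[y',x']$ with an edge in $I$. The three segments would form a geodesic of the tree, forcing $[x,y']\subset I$. This is impossible, since $[x,y']$ is a non-trivial part of the trace of a run. So at most half of the corridors are regular, and
$$\tfrac12\cN\le2U+\tfrac15(\cN+U)+2nM+4nD+4L^{-D}E+8\sqrt{n\cN}.$$
As $n\le U$, this gives $\cN\le C(DU+L^{-D}E)$. We conclude with \eqref{XN}.
\end{proof}

\begin{lemma}\label{long}
We have $Y_0\le Cm+C\log(2+Y+E)$.
\end{lemma}
\begin{proof}
Put $k=100m$. Let $x,y$ lie in a coset of $F$ of height $h\in[-m,m]$. Define
$$c(x,y)=\sum\pm(gt_\beta,c)$$
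in the free abelian group on $\Gamma\times\{a,b\}$. The sum is over the tiles $[g,g\Phi_\beta(c)]$ of level $k-h$ contained in $[x,y]$, and the sign records the direction in which they are crossed. By (T2), $\|c(x,y)+c(y,y')-c(x,y')\|_1\le6$, since only tiles passing through the center of the tripod contribute. By (T1), $c(x,x\phi_i(u))=c(xt_i,xt_iu)$.

The skeleton writes $z$ as a product of at most $m$ stable letters and at most $2n+1$ elements of $F$. By Britton's lemma, this product reduces to $z$ by removing pinches and merging adjacent elements of $F$. So $c(e,z)$ differs by at most $12n$, in $\ell^1$ norm, from the sum of $c$ over the traces of the runs and jumps. Single steps contribute nothing.

Let $\alpha=\omega_1\cdots\omega_k$. The word $z\in\cL^{3M}$ contains at least $\ell(z)L^{-k}-6M$ tiles of type $\alpha$, and they give distinct terms $(gt_\alpha,c)$ of $c(e,z)$. All but $12n$ of these terms also come from a tile $[g',g'\Phi_\beta(c)]$ in the trace of a run or a jump, with $gt_\alpha=g't_\beta$. Mapping $\Gamma$ onto the free group on $t_0,t_1$, we see that $t_\alpha t_\beta^{-1}$ has reduced length at most $m$. So $\alpha$ and $\beta$ have a common suffix of length $k-m>4\sqrt k$. If $\beta$ were good, (T3) would give $\beta=\alpha$ and $g'=g$, and the trace would have an edge in $I$. So $\beta$ is bad.

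The value of a jump contains at most $3M$ disjoint bad tiles. By (T2),
$$\ell(z)L^{-k}-6M\le12n+2E+6MY.$$
Taking logarithms proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{improve}]
Put $\varpi(v)=12^{-\|v\|}/2$. Skylines use six letters, so $\sum_v\varpi(v)\le1$. By Lemma~\ref{tuned}, the right side of \eqref{duration} is at most $\varpi(v)\exp(C(1+\|v\|)-E(v)/(2L))$. Also $|\eta|\le2^n\prod|\sigma_j|\prod(1+|\gamma_j|)$. We group the excursions according to the data $(\sigma_j),(v_j)$ of their chosen skeleton, and bound $1/Z(z)$ by Lemma~\ref{tuned}. Summing over the data that occur,
$$\cH\le\sum\mathrm e^{\Xi}\prod_j\wt(\sigma_j)|\sigma_j|\prod_j\varpi(v_j),\qquad\Xi=(q+C)Y_0+C(n+X)-\frac E{2L}.$$
Lemma~\ref{entropy}, with a fixed large $D$, gives
$$\Xi\le(q+C_1)Y_0+C_1(m+Y)-\frac E{4L},$$
where $C_1$ does not depend on $q$. Choose $q=C_1+1$. By Lemma~\ref{long} and since $m\ge1$, we have $(q+C_1)Y_0\le Cm+Y+E/(4L)$. Hence $\Xi\le C_2m+qY$.

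We now sum over all data with $m\ge1$. Each $v_j$ contributes at most $1$, each jump at most $\cH\le\epsilon$, and each defect $\kappa'=6\mathrm e^{C_2}\kappa$. A positive first or last step contributes at most $8$. Therefore
$$\cH\le\frac{(8+\kappa')^2}{1-\epsilon-\kappa'}-\frac{64}{1-\epsilon},$$
which is at most $\epsilon/4$ for small $\kappa$. No constant depends on $N$.
\end{proof}

\subsection{Choice of the measure}
\begin{lemma}\label{fixed}
For every $N$, there is $\theta$ such that $(\theta,\kappa_0)$ is tuned.
\end{lemma}
\begin{proof}
Let $\varepsilon=(\varepsilon_n)_{n\ge0}$ be vectors of norm at most $\frac12$. By (B3), there is a unique sequence of vectors $\theta_n^*$ of norm at most $\frac12$ with $\theta_n^*=A_{\omega_{n+1}}^{-1}(\theta_{n+1}^*-\varepsilon_{n+1})$. The map $\mathcal F(\varepsilon)=\theta_0^*-\varepsilon_0$ is continuous for the product topology and has norm at most $1$.

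When $\cH\le\epsilon$, take $\varepsilon_0=\theta_0-\theta$ and $\varepsilon_{n+1}=\theta_{n+1}-A_{\omega_{n+1}}\theta_n$. These vectors have norm at most $\frac12$ by \eqref{rg}. If $\theta=\mathcal F(\varepsilon)$, then $\theta_n=\theta_n^*$ for all $n$, so the parameters are tuned.

The total weight of the elements of $\mathcal E$ with value $e$ is continuous in $(\theta,\kappa)$ and at most $\cH$. Where it is less than $1$, every $Z(v)$ is finite and continuous. So $\min(\cH,\frac12)$ is continuous, and each $\varepsilon_n$ is continuous where $\cH\le\epsilon$. Let $\psi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,\epsilon/2]$ and to $0$ on $[\epsilon,\infty)$. By Brouwer's theorem, the map
$$(\theta,\kappa)\longmapsto\big(\mathcal F(\psi(\cH)\varepsilon),\ \psi(2\cH)\kappa_0\big)$$
has a fixed point in $[-1,1]^2\times[0,\kappa_0]$. At this point $\cH<\epsilon/2$, since otherwise $\kappa=0$ and then $\cH=0$. So $\psi(\cH)=1$ and the point is tuned. Proposition~\ref{improve} gives $\cH\le\epsilon/4$, whence $\kappa=\kappa_0$.
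\end{proof}

\begin{proof}[Proof of Theorem~\ref{counter}]
Let $N\to\infty$ along a subsequence on which the vectors $\theta$ of Lemma~\ref{fixed} converge. Let $\nu$ be the limit measure, $r=\nu(\Gamma)$ and $\mu=\nu/r$. Then $\mu$ is admissible. The excursions with value $e$ are the first return loops, and by Fatou's lemma they satisfy $\sum\wt(\eta)|\eta|\le\epsilon$. Hence
\begin{equation}\label{conv}
\sum_nn\,r^n\mu^{*n}(e)\le\frac{\epsilon}{(1-\epsilon)^2},
\end{equation}
and in particular $r\le R$.

Let $z\in\cL$. For $T\le N$, every path with value $z$ and duration at most $T$ is a run. By \eqref{duration} and Lemma~\ref{tuned}, the longer runs with value $z$ weigh at most $C(z)/T$, uniformly in $N$. So $Z(z)\to G_r(e,z)$.

Put $y_n=\Phi_n(a)$ and $y_n'=\Phi_n(b)$. Apply Lemma~\ref{mult} to split off their first letters, and let $N\to\infty$. We get
$$\nu(a)K_r(a,y_n)\ge2^{-1-1/L},\qquad\nu(b)K_r(b,y_n')\ge2^{-1/L}.$$
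The two lower bounds add up to more than $1$, whereas $\nu(a)K_r(a,y)+\nu(b)K_r(b,y)\le1$ for every $y$. So $(y_n)$ and $(y_n')$ have no common accumulation point in the $r$-Martin compactification.

The elements $g_n=t_{\omega_1}\cdots t_{\omega_n}$ form a geodesic ray, because $g_n$ has height $n$. Since $d(g_n,y_n)\le n+1$, the Gromov product of $g_n$ and $y_n$ at $e$ is at least $(|y_n|-1)/2$. This tends to infinity, as the $y_n$ are distinct. The same holds for $y_n'$, so both sequences converge to the endpoint of this ray. The $r$-Martin compactification is therefore not the Gromov compactification, and Theorem~\ref{main} rules out $r<R$. Thus $r=R$, which proves (1), and \eqref{conv} is (3).

Finally, suppose that the inequality in (2) held for some $C$. By (G2) and \eqref{harnack}, so would \eqref{ancona}. Lemma~\ref{poly} would give $\Theta(\mu,R)<\infty$, and Proposition~\ref{martin} would contradict (1).
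\end{proof}

\end{document}
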